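\documentclass[a4paper,12pt]{amsart}
\usepackage{amsmath,amssymb,url}
\theoremstyle{plain}
\newtheorem{theorem}{\indent\sc Theorem}[section]
\newtheorem{lemma}[theorem]{\indent\sc Lemma}
\newtheorem{corollary}[theorem]{\indent\sc Corollary}
\newtheorem{proposition}[theorem]{\indent\sc Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{\indent\sc Definition}
\newtheorem{example}[theorem]{\indent\sc Example}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\Sob}{\mathcal{H}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\sign}{\operatorname{sign}}
\newcommand{\NS}{\operatorname{NS}}

\begin{document}
\title{Levi-flat hypersurfaces in every K3 surface}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that every K3 surface contains a one-parameter family of compact real analytic Levi-flat hypersurfaces.
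The leaves can be taken dense and biholomorphic to $\C$ or $\C^*$ if and only if the Picard number is at most $19$.
In that case the hypersurfaces can also be taken to be $3$-tori if and only if the period plane contains no integral class of square $2$.
No Diophantine condition is needed.
\end{abstract}
\maketitle

\section{Introduction}

This paper determines which K3 surfaces contain Levi-flat hypersurfaces of the kind found by Koike and Uehara \cite{KU1}.
For a K3 surface $X$ with holomorphic $2$-form $\sigma$, let $\rho(X)$ be the Picard number, and let $P_X\subset H^2(X,\R)$ be the \emph{period plane}, spanned by $[\re\sigma]$ and $[\im\sigma]$.
A \emph{Levi-flat hypersurface} will mean a compact connected $C^\infty$ real hypersurface foliated by complex curves. We consider the following condition on it:
\begin{equation}\tag{$*$}
\text{every leaf is dense and is biholomorphic to $\C$ or to $\C^*$.}
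\end{equation}
A \emph{band} in $X$ is an open set $V$ with a proper pluriharmonic submersion $\varphi\colon V\to I$ onto an interval, with connected fibers.
Its \emph{levels} $\varphi^{-1}(t)$ form a one-parameter family of real analytic Levi-flat hypersurfaces.
Our main result is the following.

\begin{theorem}\label{thm:main}
Let $X$ be any K3 surface.\\
$(i)$ $X$ contains a band.\\
$(ii)$ $X$ contains a Levi-flat hypersurface satisfying $(*)$ if and only if $\rho(X)\le19$.\\
$(iii)$ $X$ contains a Levi-flat hypersurface diffeomorphic to $S^1\times S^1\times S^1$ and satisfying $(*)$ if and only if $\rho(X)\le 19$ and $P_X$ contains no integral class of square $2$.\\
Moreover, when the condition in $(ii)$ or $(iii)$ holds, $X$ contains infinitely many pairwise non-isotopic bands all of whose levels are of the stated kind.
\end{theorem}

A real analytic manifold diffeomorphic to a torus is $C^\omega$-diffeomorphic to it.
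So part $(iii)$ describes exactly the K3 surfaces that have the properties $(ii)$ and $(iii)$ of \cite[Theorem 1.1]{KU1}.
In the period domain, which has real dimension $40$, the exceptions are countably many points and a locally finite union of submanifolds of real dimension $20$.
The very general point of these submanifolds has Picard number $0$.
When $\rho(X)\le19$ and $P_X$ does contain a class of square $2$, our hypersurfaces are Heisenberg nilmanifolds.

\begin{corollary}\label{cor:main}
Let $X$ be a K3 surface with $\rho(X)\le19$, projective or not.\\
$(i)$ There is a holomorphic immersion $\C\to X$ whose image has a compact real analytic hypersurface as its closure.\\
$(ii)$ There is a nef class of square zero, not proportional to a rational class, which contains infinitely many smooth closed semipositive $(1,1)$-forms.
\end{corollary}

Koike and Uehara obtained a $19$-dimensional family of K3 surfaces with bands by gluing two rational surfaces \cite{KU1}, and later found projective examples \cite{KU2}.
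Their construction rests on Arnol'd's linearization theorem \cite{A}, and so on a Diophantine condition.
Lequen \cite{Le} combined it with the dynamics of the monodromy group on the period domain, and proved that \emph{almost every} K3 surface contains infinitely many linear Levi-flat hypersurfaces.
To our knowledge this was the strongest existence result.
A class as in Corollary \ref{cor:main} $(ii)$ was exhibited on a Kummer surface by Fu and Ouyang \cite{FO}.

The outline of our construction is as follows.
We first show that certain model hypersurfaces persist under all deformations compatible with their cohomology (Theorem \ref{thm:persist}).
No small divisors appear, because the holomorphic $2$-form reduces the linearized problem to a Beurling transform along the leaves.
This cancellation was discovered by Chen, Filip, Sun, Tosatti and Zhang \cite{CFSTZ}, who used it to construct a flat metric near any smooth anticanonical curve of square zero.
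We adapt it to compact hypersurfaces, including nilmanifolds.
We then move the period of $X$ close to that of a surface containing a model, by Ratner's theorem and Verbitsky's description of orbit closures \cite{R,V}.
Period planes containing exactly one rational line need a separate model for each value of the square of its generator.
The same division into cases is used in the proof that K3 surfaces are Oka \cite{O} (see also \cite{XZ}), where maps from $\C$ times a disc are built by symplectic sewing of annuli.
Finally, the obstruction in $(iii)$ comes from cutting $(X,\re\sigma)$ symplectically along the torus and using the covering radius of $E_8$.

We do not claim that our levels are CR isomorphic to the linear ones of \cite{KU1,Le}; compare the non-linearizable neighborhoods in \cite{FT}.
Nor do we treat Levi-flat hypersurfaces with hyperbolic leaves.

The paper is organized as follows.
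In \S2 we introduce the models and state the persistence theorem.
In \S3 we find them in some explicit K3 surfaces.
In \S4 we construct the bands, and in \S5 we prove the necessary conditions.
In \S6 we deduce Theorem \ref{thm:main} and Corollary \ref{cor:main}.
In \S7 we prove the persistence theorem.

\section{Model hypersurfaces and their deformation}\label{sec:models}

Let $M$ be a closed connected $3$-manifold.
A \emph{frame} on $M$ is a pair $(\theta,\zeta)$ of a closed real $1$-form and a complex $1$-form such that $\theta\wedge\zeta$ is closed and $\theta\wedge\zeta\wedge\bar\zeta$ has no zero.
Let $\F$ be the foliation $\theta=0$. Define a complex vector field $Z$ by $\theta(Z)=\bar\zeta(Z)=0$ and $\zeta(Z)=1$.
Since $\zeta$ is closed along the leaves, $[Z,\bar Z]=0$, and $|\zeta|^2$ is a complete flat metric on each leaf.
In particular every non-compact leaf is conformal to $\C$ or $\C^*$.

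Let $\Sob$ be the Sobolev space of complex functions on $M$ with five derivatives in $L^2$. It is a Banach algebra contained in $C^3(M)$.

\begin{definition}
A frame is \emph{$K$-tame} if there is a linear operator $S\colon\Sob\to\Sob$ of norm at most $K$ such that $\bar ZSf=Zf$ for all $f\in\Sob$, and $S\bar Zf=Zf$ whenever $f,\bar Zf\in\Sob$.
\end{definition}

\begin{theorem}\label{thm:persist}
Let $X_0$ be a K3 surface with holomorphic $2$-form $\sigma_0$. Let $M\subset X_0$ be a closed connected real hypersurface with $\sigma_0|_M=\theta_0\wedge\zeta_0$ for a frame $(\theta_0,\zeta_0)$.
Let $X_\nu$ $(\nu\ge1)$ be K3 surfaces with the same underlying manifold, whose holomorphic $2$-forms $\sigma_\nu$ converge to $\sigma_0$ in $C^\infty$.
Assume that there are $K$-tame frames $(\theta_\nu,\zeta_\nu)$ on $M$, with $K$ independent of $\nu$, converging to $(\theta_0,\zeta_0)$ in $C^\infty$, such that\\
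$(a)$ $\sigma_\nu|_M-\theta_\nu\wedge\zeta_\nu$ is exact, and\\
$(b)$ every leaf of $\theta_\nu$ is dense in $M$.\\
Then for large $\nu$ the surface $X_\nu$ contains a band whose levels are isotopic to $M$ and satisfy $(*)$.
\end{theorem}

See \S\ref{sec:persist} for the proof. We apply it to two kinds of frames.

\begin{example}\label{ex:const}
A frame with constant coefficients on $\R^3/\Z^3$ is $1$-tame for the standard norm.
Indeed, $Z$ and $\bar Z$ multiply $e^{2\pi i\langle k,x\rangle}$ by $2\pi i\langle k,Z\rangle$ and $2\pi i\overline{\langle k,Z\rangle}$.
Let $S$ multiply it by the quotient of these two numbers, or by $1$ if they vanish.
\end{example}

\begin{example}\label{ex:cyl}
Let $a\in\R$ and $n\in\Z$. Let $q\colon\R\to\C$ be smooth, with $\re q>0$ and $q(t+1)=q(t)+ni$.
Let $M(a,q)$ be the quotient of $(\C/i\Z)\times(\R/\Z)$ by the group generated by
\[
\beta(z,t)=(z+q(t),\,t+a).
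\]
The translations $z\mapsto z+iy$ make it a circle bundle over a $2$-torus, with Euler number $\pm n$.
The forms $\theta=dt$ and $dt\wedge dz$ descend to $M(a,q)$. Writing the latter as $\theta\wedge\zeta$, we get a frame with $Z=\partial/\partial z$.
If $a$ is irrational, all leaves are dense cylinders.

Let $A_1$ and $A_2$ be the tori swept out by the circle action from the loop $\{z=0\}$ and from a path joining $(0,0)$ to $\beta(0,0)$.
If $n\neq0$, they form a basis of $H_2(M(a,q),\Z)$.
If $n=0$, a basis is obtained by adding the torus $A_3=\{(\tau q(t),t+\tau a)\mid 0\le \tau\le1,\ t\in\R/\Z\}$.
With suitable orientations,
\begin{equation}\label{eq:periods}
\int_{A_1}dt\wedge dz=i,\qquad \int_{A_2}dt\wedge dz=ia,\qquad \int_{A_3}dt\wedge dz=\int_0^1q\,dt .
\end{equation}
\end{example}

For $(a,c)\in\R\times\C$ near $(0,0)$, the manifolds $M(a,q+c)$ form a smooth family.
We trivialize it, and so obtain frames on $M(0,q)$ that depend smoothly on $(a,c)$.

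\begin{lemma}\label{lem:tame}
For $(a,c)$ near $(0,0)$, these frames are $K$-tame with a single constant $K$.
\end{lemma}

\begin{proof}
All constants below are uniform in $(a,c)$. Write $z=x+iy$.
Averaging the inner product of $\Sob$ over the circle action gives an equivalent norm, for which $\Sob$ is the orthogonal sum of the spaces $\Sob_k=\{f\mid\partial_yf=2\pi ikf\}$, $k\in\Z$.
On $\Sob_k$ we have $2Z=\partial_x+2\pi k$ and $2\bar Z=\partial_x-2\pi k$.

Let $\phi_\tau$ be the flow of $\partial_x$. It preserves a volume form and each $\Sob_k$.
In the charts given by a fundamental domain of $\beta$, it is a translation followed by $\beta^l$ with $|l|\le C(1+|\tau|)$.
Since $q'$ is periodic, the derivatives of $\beta^l$ of orders $1,\dots,5$ are $O(1+|l|)$. Hence
$\|f\circ\phi_\tau\|\le C(1+|\tau|)^5\|f\|$.
For $k\ne0$ with sign $\epsilon$, the operator
\[
R_kf=-\epsilon\int_0^\infty e^{-2\pi|k|\tau}f\circ\phi_{\epsilon\tau}\,d\tau
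\]
therefore has norm at most $C'/|k|$ on $\Sob_k$. It is a two-sided inverse of $\partial_x-2\pi k$.
Put $S=1+4\pi kR_k$ on $\Sob_k$ for $k\neq0$, and $S=1$ on $\Sob_0$.
Then $S$ is uniformly bounded, and on each $\Sob_k$ both $\bar ZS$ and $S\bar Z$ equal $\bar Z+2\pi k=Z$.
\end{proof}

\section{Examples}\label{sec:examples}

We identify $H_2$ and $H^2$ of a K3 surface by Poincar\'e duality. We write $\NS(X)$ for the N\'eron--Severi lattice and $T(X)$ for its orthogonal complement.

\subsection{Kummer surfaces}\label{sec:kummer}
Let $Y$ be a complex $2$-torus with linear real coordinates $x_1,\dots,x_4\in\R/\Z$, and let $X_0$ be its Kummer surface.
The torus $M=\{x_4=1/4\}$ is disjoint from $-M$, so it embeds in $X_0$, and $\sigma_0|_M=\theta_0\wedge\zeta_0$ for a constant frame.
The constant $2$-forms on $Y$ define classes on $X_0$. Hence a basis $A_1,A_2,A_3$ of $H_2(M,\Z)$ remains linearly independent in $X_0$.

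\subsection{Inose surfaces}
The period plane of a Kummer surface contains only integral classes of square divisible by $4$, so we need further examples.

\begin{proposition}\label{prop:inose}
For each integer $h\ge1$ there are a K3 surface $X_0$, a primitive integral class $\ell\in P_{X_0}$ with $\ell^2=2h$, and a hypersurface $M\cong M(0,q)$ in $X_0$, with the following properties.\\
$(i)$ $\sigma_0|_M=dt\wedge dz$ for a holomorphic $2$-form $\sigma_0$.\\
$(ii)$ $A_1,A_2$ are linearly independent in $X_0$, and form a basis of the kernel of $\ell$ on $H_2(M,\Z)$.\\
$(iii)$ $n=0$ if $h\ge2$, and $n=\pm1$ if $h=1$.
\end{proposition}

\begin{proof}
We begin with a general remark.
Let $\pi\colon X_0\to\mathbb{P}^1$ be an elliptic fibration with a section, and let $\Gamma$ be a smooth simple closed curve of regular values.
Let $\alpha$ be a primitive homology class of the fiber that is invariant along $\Gamma$.
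Integrating $\sigma_0$ over $\alpha$ gives a $1$-form $\vartheta$ on $\Gamma$.
Suppose that $\vartheta$ is a constant multiple of a nowhere vanishing real form.
After scaling $\sigma_0$, we have $\vartheta=i\,dt$ for a parameter $t\in\R/\Z$ on $\Gamma$.
Let $z$ be the integral along the fibers of $\iota_{\partial_t}\sigma_0$, starting from the section.
The fiber over $t$ is then $\C/\langle i,q(t)\rangle$ with $\re q>0$ and $q(t+1)=q(t)+ni$, where $n$ is determined by the monodromy.
Thus $M=\pi^{-1}(\Gamma)$ is $M(0,q)$, and $(i)$ holds.

Here $A_2$ is the class of a fiber, so $\ell\cdot A_2=0$ for every $\ell\in P_{X_0}$.
The classes $A_1,A_2$ are independent in $X_0$, because $\sigma_0\cdot A_1\ne0=\sigma_0\cdot A_2$ and $A_2\neq0$.
Any torus swept out along $\Gamma$ by loops in the class $\alpha$ is homologous to $\pm A_1$ modulo $A_2$.

Now take $R>1$ with $R^2\notin\Q$. Let $E_1=\C/\langle1,iR\rangle$ and $E_2=\C/\langle1,ihR\rangle$.
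Normalize the $j$-function by $j(i)=1$, so that their invariants satisfy $1<j_1\le j_2$, with equality only if $h=1$.
Let $X_0$ be the elliptic surface over the $s$-line given by
\begin{equation}\label{eq:inose}
y^2=x^3-3px+s+s^{-1}-2r,
\end{equation}
where $p=(j_1j_2)^{1/3}$ and $r=\sqrt{(j_1-1)(j_2-1)}$.
By the theorem of Shioda and Inose \cite{SI,I,Sh}, it is a K3 surface with fibers of type $\mathrm{II}^*$ at $s=0,\infty$, and $T(X_0)$ is Hodge isometric to the transcendental lattice of $E_1\times E_2$.

Write the coordinates of $E_1,E_2$ as $u_1+iRv_1$ and $u_2+ihRv_2$. The holomorphic $2$-form of $E_1\times E_2$ is
\[
(du_1\wedge du_2-hR^2dv_1\wedge dv_2)+iR\,(dv_1\wedge du_2+h\,du_1\wedge dv_2).
\]
The second bracket is a primitive class of square $2h$, and the first is not proportional to a rational class.
Hence $T(X_0)$ has rank $3$, and $P_{X_0}\cap H^2(X_0,\Z)=\Z\ell$ with $\ell^2=2h$.

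Put $\sigma=(ds/s)\wedge(dx/y)$.
Complex conjugation of the coordinates takes $\sigma$ to $\bar\sigma$, so it preserves $\Z\ell$. Consequently
\begin{equation}\label{eq:real}
\text{$\ell$ is a real multiple of $[\re\sigma]$ or of $[\im\sigma]$.}
\end{equation}

\emph{The case $h\ge2$.}
Let $\Gamma$ be the circle $|s|=1$. Writing $j_k=\cosh^2 t_k$ with $t_k>0$, we find $p^{3/2}-r=\cosh(t_1-t_2)>1$.
So $|s+s^{-1}-2r|<2p^{3/2}$ on $\Gamma$, and the cubic in \eqref{eq:inose} has three distinct real roots there.
The monodromy along $\Gamma$ is therefore trivial.
The cycles over the two intervals between the roots form a basis of the homology of the fiber. The period of $dx/y$ is real on one and imaginary on the other.
The general remark applies to either cycle.
They sweep out two tori on which $\sigma$ has non-zero periods, one imaginary and one real.
By \eqref{eq:real}, $\ell$ vanishes on exactly one of these tori. Taking the corresponding cycle as $\alpha$, we get $(ii)$.

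\emph{The case $h=1$.}
After a real scaling of $x$ and $y$, equation \eqref{eq:inose} becomes
\[
y^2=(x+1)^2(x-2)+\varepsilon\,(s+1)^2/s,\qquad\varepsilon=1/j_1 .
\]
Take $R$ large, so that $\varepsilon$ is small.
Over the annulus $3/2<|s|<5/2$ the fibers are smooth. Their vanishing cycle $\alpha$ is a lift of the circle $|x+1|=1$.
The function $(s+1)^2/s$ has winding number $1$ on $|s|=2$, so $n=\pm1$ by the Picard--Lefschetz formula.

The period $\int_\alpha dx/y$ is holomorphic in $s$ and tends uniformly to a non-zero constant as $\varepsilon\to0$.
Hence $\vartheta$ is a constant multiple of $dw/w$, where $w=se^{g(s)}$ and $g$ is holomorphic and small.
The remark applies to the curve $\Gamma=\{|w|=2\}$ near $|s|=2$.

It remains to prove $\ell\cdot A=0$, where $A$ is a lift of the torus $\{|x+1|=1,\ |s|=2\}$.
On $A$, the function $y$ is $i$ times a Laurent series in $x+1$ and $s$ with real coefficients. So $\sigma\cdot A$ is imaginary, and it is non-zero.
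The section, a fiber, and the components of the fibers at $s=0,\infty,-1$ (of types $\mathrm{II}^*,\mathrm{II}^*,\mathrm{I}_2$) span a lattice of rank $19=\rho(X_0)$.
These curves are disjoint from $A$, so $A\in T(X_0)$. Also $A^2=0$.

Suppose $\ell\cdot A\ne0$. By \eqref{eq:real}, $\ell$ is then proportional to $[\im\sigma]$, and $[\re\sigma]$ is an irrational direction in the plane $T(X_0)_\R\cap\ell^\perp$.
The projection of $A$ to this plane is rational and orthogonal to $[\re\sigma]$, so it is zero.
Thus $A$ is a non-zero multiple of $\ell$, which contradicts $A^2=0$.
\end{proof}

\section{Orbits in the period domain and construction of the bands}

Let $X$ be a K3 surface with $\rho(X)\le19$, and identify $H^2(X,\Z)$ with the K3 lattice $\Lambda$.
The plane $P_X$ is not rational, so there are two cases.

\emph{Case 0}: $P_X\cap\Lambda=0$. Put $L=\Lambda$ and $k=3$, and let $\mathcal D$ be the period domain.

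\emph{Case 1}: $P_X\cap\Lambda=\Z\ell$ with $\ell^2=2h$. Put $L=\ell^\perp\subset\Lambda$, $k=2$ and
\[
\mathcal D=\{[\ell+iw]\mid w\in L_\R,\ w^2=2h\}.
\]

In both cases the period $[\sigma]$ of $X$ lies in $\mathcal D$.
Let $G$ be the group of isometries of $\Lambda$ of determinant $1$ which, in Case 1, fix $\ell$. It acts on $L$ as a subgroup of finite index in $SO(L)$.

\begin{lemma}[cf.\ {\cite[Theorem 2.5]{V}}]\label{lem:dense}
For every subgroup $G'\subset G$ of finite index, the orbit $G'[\sigma]$ is dense in $\mathcal D$.
\end{lemma}

\begin{proof}
Case 0 is \cite[Theorem 2.5 (ii)]{V}.
In Case 1, write $[\sigma]=[\ell+iw]$. We may assume that $G'$ lies in the connected group $SO^\circ(L_\R)\cong SO^\circ(2,19)$, which acts transitively on $\mathcal D$.
The identity component $H\cong SO^\circ(1,19)$ of the stabilizer of $w$ is generated by unipotent elements.
It is a maximal connected subgroup, because it acts irreducibly on the quotient of the Lie algebras.
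By Ratner's orbit closure theorem \cite{R}, either $G'H$ is dense in $SO^\circ(L_\R)$, or $G'\cap H$ is a lattice in $H$.
In the second case, Borel's density theorem shows that the fixed space of $G'\cap H$ is $\R w$.
This line would then be rational, contrary to $P_X\cap\Lambda=\Z\ell$.
\end{proof}

\begin{proposition}\label{prop:exist}
$X$ contains infinitely many pairwise non-isotopic bands whose levels satisfy $(*)$.
The levels are $3$-tori, except in Case 1 with $h=1$, where they are circle bundles of Euler number $\pm1$ over a $2$-torus.
\end{proposition}

\begin{proof}
Take $(X_0,\sigma_0,M)$ from \S\ref{sec:kummer} in Case 0, and from Proposition \ref{prop:inose} in Case 1.
Identify $H^2(X_0,\Z)$ with $\Lambda$.
In Case 1 we can make the two classes named $\ell$ coincide, since primitive vectors of $\Lambda$ with equal squares are equivalent under $O(\Lambda)$ \cite[Chapter 14]{H}.
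Then $[\sigma_0]\in\mathcal D$, and $A_1,\dots,A_k$ are independent vectors of $L$.

\emph{Choice of the periods.}
As $\rho(X)\le19$, there are independent vectors $u_1,\dots,u_k\in T(X)\cap L$. Put
\[
\Delta(g)=\det\,(gu_l\cdot A_m)_{1\le l,m\le k}\qquad(g\in G).
\]
This is a matrix coefficient of the non-trivial irreducible representation $\bigwedge^kL_\C$ of $SO(L_\C)$, formed with non-zero vectors. So it is not constant.
Given $N$, let $Q=\prod_{|l|\le N}(\Delta-l)$.
Since $G$ is Zariski dense in $SO(L_\C)$, some $g_0\in G$ has $Q(g_0)\ne0$.
Let $G'\subset G$ be a principal congruence subgroup of level larger than $|Q(g_0)|$.
The polynomial $Q$ has integer coefficients, so it has no zero on $g_0G'$. That is, $|\Delta|>N$ on $g_0G'$.
By Lemma \ref{lem:dense}, $g_0G'[\sigma]$ is dense in $\mathcal D$.
We thus find $g_\nu\in G$ with
\[
g_\nu[\sigma]\to[\sigma_0],\qquad 0<|\Delta(g_\nu)|\to\infty .
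\]

By the local Torelli theorem, for large $\nu$ there are small deformations $X_\nu$ of $X_0$ with periods $g_\nu[\sigma]$. We realize them on the manifold $X_0$, with $\sigma_\nu\to\sigma_0$ in $C^\infty$.
By the global Torelli theorem there is an isomorphism $X\cong X_\nu$ inducing $\pm g_\nu$ on $T(X)$ \cite[Chapters 7, 8]{H}. Here we use that reflections in $(-2)$-classes of $\NS(X)$ act trivially on $T(X)$.
An integral class with zero $\sigma_\nu$-period lies in $\NS(X_\nu)$, so it is orthogonal to every $g_\nu u_l$.
Since $\Delta(g_\nu)\neq0$, it follows that
\begin{equation}\label{eq:indep}
\sigma_\nu\cdot A_1,\dots,\sigma_\nu\cdot A_k\ \text{ are linearly independent over $\Q$.}
\end{equation}

\emph{Choice of the frames in Case 0.}
Let $\varpi_\nu$ be the constant $2$-form on $M$ cohomologous to $\sigma_\nu|_M$. It converges to $\theta_0\wedge\zeta_0$.
For large $\nu$ the kernels of $\re\varpi_\nu$ and $\im\varpi_\nu$ span a plane. Let $\theta_\nu$ be a constant form defining this plane.
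Then $\varpi_\nu=\theta_\nu\wedge\zeta_\nu$ for a constant frame, which can be chosen to converge to $(\theta_0,\zeta_0)$.
If $\theta_\nu$ were proportional to an integral form, the Poincar\'e dual of that form would have zero period, contrary to \eqref{eq:indep}.
So all leaves are dense.

\emph{Choice of the frames in Case 1.}
Scale $\sigma_\nu$ by constants tending to $1$ so that $\sigma_\nu\cdot A_1=i$.
Because $\ell\cdot A_1=\ell\cdot A_2=0$ and $[\sigma_\nu]\in\mathcal D$, the ratio $a_\nu=(\sigma_\nu\cdot A_2)/(\sigma_\nu\cdot A_1)$ is real.
It tends to $0$, and it is irrational by \eqref{eq:indep}.
Put $c_\nu=(\sigma_\nu-\sigma_0)\cdot A_3$ if $n=0$, and $c_\nu=0$ otherwise.
By \eqref{eq:periods}, the frames of $M(a_\nu,q+c_\nu)$ satisfy conditions $(a)$ and $(b)$ of Theorem \ref{thm:persist}.

In both cases the frames are uniformly tame, by Example \ref{ex:const} and Lemma \ref{lem:tame}.
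Theorem \ref{thm:persist} gives a band in $X_\nu\cong X$ for each large $\nu$.
Let $M_\nu\subset X$ be one of its levels.
Let $B_1,\dots,B_k$ be a basis of $H_2(M_\nu,\Z)$ in Case 0, and of the kernel of $\ell$ on this group in Case 1.
The number $|\det(u_l\cdot B_m)|$ is an isotopy invariant of $M_\nu$, and it equals $|\Delta(g_\nu)|$.
Hence infinitely many isotopy classes occur.
\end{proof}

\section{Obstructions}

Throughout this section, $M$ is a Levi-flat hypersurface satisfying $(*)$ in a K3 surface $X$, and $\F$ is its foliation.
Since $X$ is simply connected, $M$ divides it into two compact pieces $M^\pm$, and $\F$ is transversely orientable.

The Ahlfors current of a parabolic leaf gives a non-zero transverse invariant measure for $\F$ (see \cite{Su}). Let $\mu$ be any such measure.
As all leaves are dense, $\mu$ has no atoms and is positive on open transversals.
Integration over the leaves against $\mu$ defines a class $v\in H_2(M,\R)$. Its image in $X$, also written $v$, is the class of a non-zero closed positive $(1,1)$-current.
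Let $W$ be the image of $H_2(M,\Q)$ in $H_2(X,\Q)$. It is isotropic, because $M$ can be pushed off itself.

\subsection{The Picard number}

\begin{lemma}\label{lem:irr}
We have $W_\R\cap H^{1,1}(X)=\R v$, and this line is not rational. In particular $\dim W\ge2$ and $\rho(X)\le19$.
\end{lemma}

\begin{proof}
The equality holds because $H^{1,1}(X,\R)$ has signature $(1,19)$.
Suppose that a positive multiple $e$ of $v$ is integral.
Then $e^2=0$ and $e$ is positive on K\"ahler classes, so $h^0(e)\ge2$ by Riemann--Roch.
Take $D\in|e|$ passing through a point of $M$.
No component of $D$ lies in $M$, as there is no compact leaf.
So $D$ meets the leaves in isolated points with positive multiplicities, and these intersections persist on nearby plaques.
Integrating them against $\mu$ gives $v\cdot D>0$, which contradicts $e^2=0$.
Finally, if $\rho(X)=20$, then $H^{1,1}(X,\R)$ is a rational subspace, and so is its intersection with $W_\R$.
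\end{proof}

\subsection{The topology of a Levi-flat torus}
From now on $M$ is diffeomorphic to the $3$-torus.
Fix a vector field $\xi$ on $M$ positively transverse to $\F$.
On the universal cover $\widetilde M$, the measure $\mu$ integrates to a continuous function $f$, constant on leaves and strictly increasing along $\xi$.
For $g\in H_1(M,\Z)$ we have $f\circ g=f+\lambda(g)$, where $\lambda\in H^1(M,\R)$ is Poincar\'e dual to $v$.
The flow of $\xi$, reparametrized by $f$, gives a homeomorphism $\widetilde M\cong f^{-1}(0)\times\R$.
So the level sets of $f$ are connected and simply connected, and each is a single leaf.
It follows that $\F$ has no holonomy and that each leaf in $M$ has fundamental group $\ker\lambda$.

\begin{lemma}\label{lem:top}
$H_2(M,\Q)\to H_2(X,\Q)$ is injective. Moreover $b_1(M^\pm)=0$ and $\chi(M^\pm)=12$.
\end{lemma}

\begin{proof}
The time-one map of $\xi$ increases $f$ by at least a positive constant.
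Approximate $f$ by a smooth function with the same periods, and average it along the flow of $\xi$ for time one.
Its differential is a closed $1$-form on $M$ that is positive on $\xi$.
After perturbing to rational periods, we get a fibration $M\cong T^2\times S^1\to S^1$ with fibers transverse to $\xi$.
Thus $T\F$ is homotopic to the tangent plane field of the fibers.

Consequently the almost complex structure of $M^\pm$ extends to a closed manifold $M^\pm\cup(T^2\times D^2)$.
Its first Chern class vanishes on $M^\pm$, so it is a multiple of $[T^2]$ and has square zero.
The formula $c_1^2=2\chi+3\sign$ and Novikov additivity give
\begin{equation}\label{eq:c1}
2\chi(M^\pm)+3\sign(M^\pm)=0 .
\end{equation}

Put $b^\pm=b_1(M^\pm)$, and let $p^\pm$ be the positive index of the intersection form of $M^\pm$.
The Mayer--Vietoris sequence shows that $H_1(M,\Z)\to H_1(M^\pm,\Z)$ is onto and that $\dim W=3-b^+-b^-$.
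By duality, $b_3(M^\pm)=0$ and the intersection form of $M^\pm$ has a radical of dimension $3-b^\pm$.
Hence $\chi(M^\pm)=4-2b^\pm+2p^\pm-\sign(M^\pm)$, and \eqref{eq:c1} becomes
\[
\sign(M^\pm)=-8+4(b^\pm-p^\pm).
\]
The two signatures add up to $-16$. With Lemma \ref{lem:irr} this gives $p^++p^-=b^++b^-\le1$.

Suppose, say, that $b^+=1$. Then $\sign(M^+)$ is $-4$ or $-8$.
A generator of $H^1(M^+,\Z)$ restricts to a primitive class on $M$. It is therefore dual to an oriented $3$-manifold in $M^+$ bounded by one linear $2$-torus of $M$.
So the spin structure induced by $X$ on this $2$-torus bounds, and the $2$-torus has a circle factor with the bounding spin structure.
Glue $T^2\times D^2$ to $M^+$ with this circle as meridian.
The result is a closed spin $4$-manifold of signature $-4$ or $-8$, contradicting Rokhlin's theorem.
Hence $b^\pm=p^\pm=0$, and the lemma follows.
\end{proof}

\subsection{Integral classes in the period plane}
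Assume now that $P_X$ contains an integral class $\ell\ne0$. Scale $\sigma$ so that the symplectic form $\omega=\re\sigma$ represents $\ell$.

\begin{lemma}\label{lem:circle}
The kernel of $\omega|_M$ is generated by a free circle action on $M$.
\end{lemma}

\begin{proof}
By Lemmas \ref{lem:irr} and \ref{lem:top}, the kernel of $\sigma$ on $H_2(M,\R)$ is the line $\R v$.
So the classes of $\re\sigma|_M$ and $\im\sigma|_M$ are linearly independent.
Let $\alpha\in H_1(M,\Z)$ be a primitive class whose Poincar\'e dual is proportional to $\ell|_M$.
Then $\ell\cdot v=0$ means $\lambda(\alpha)=0$.
As $v$ is irrational, $\ker\lambda=\Z\alpha$. Thus every leaf is a cylinder with fundamental group $\Z\alpha$.

Let $\widehat M=\widetilde M/\Z\alpha$. For $b\in\R$, let $\alpha_b$ be a loop of class $\alpha$ in the leaf $\{f=b\}\subset\widehat M$.
Define $\Psi(x)$ as the integral of $\sigma$ over a $2$-chain in $\widehat M$ with boundary $\alpha_{f(x)}-\alpha_0$.
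This is independent of the choices, since $H_2(\widehat M)=0$ and $\sigma$ vanishes on the leaves.
The function $\Psi$ is constant on leaves. It is smooth, because in the absence of holonomy a loop can be moved smoothly to nearby leaves.

For $g\in H_1(M,\Z)$, the difference $\Psi\circ g-\Psi$ is, up to sign, the period of $\sigma$ on the torus $\alpha\times g$.
These tori span the kernel of $\ell$ on $H_2(M,\R)$.
Hence $\re\Psi$ descends to $M$, and so is constant by density of the leaves.
The form $\theta=d\im\Psi$ also descends, and it is not exact.
Its zero set is closed and is a union of leaves, so it is empty.

Write $\sigma|_M=\theta\wedge\zeta$. Then $(\theta,\zeta)$ is a frame, and $d\Psi=i\theta$ says that $\int_\alpha\zeta=\pm i$ on every leaf.
So $\int\zeta$ identifies each leaf with $\C/i\Z$.
The real vector field $Y$ tangent to $\F$ with $\zeta(Y)=i$ generates a free circle action, and it spans the kernel of $\omega|_M=\theta\wedge\re\zeta$.
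\end{proof}

We need two facts from symplectic topology.
First, a closed symplectic $4$-manifold with $c_1\cdot[\omega]>0$ is a blow-up of a rational or ruled surface \cite{Liu,OO}.
Second, for any symplectic form on $\mathbb{P}^2\#9\overline{\mathbb{P}}{}^2$, the class $c_1$ is primitive, and every integral class $E$ with $E^2=-1$ and $c_1\cdot E=1$ has positive area.
Indeed, up to diffeomorphism the form is deformation equivalent to a K\"ahler form on a generic rational elliptic surface.
There such an $E$ is the class of a section, and the classes of symplectic exceptional spheres are invariant under deformation (see \cite{LL} and \cite[Chapter 13]{MS}).

\begin{proposition}\label{prop:obstruction}
We have $\ell^2\ge4$.
\end{proposition}

\begin{proof}
By Lemma \ref{lem:circle} we can cut $(X,\omega)$ along $M$ \cite{Ler}.
Collapsing the circles in the boundary of $M^\pm$ gives closed symplectic manifolds $(N^\pm,\omega^\pm)$, each containing the symplectic surface $F=M/S^1$.
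As $M$ is a $3$-torus, $F$ is a torus and the bundle $M\to F$ is trivial.
So $F^2=0$, and the area $m$ of $F$ is a period of $\omega$, hence a positive integer.
Also
\[
[\omega^+]^2+[\omega^-]^2=\ell^2,\qquad b_1(N^\pm)=0,\qquad\chi(N^\pm)=12 .
\]

Since $c_1(X,\omega)=0$, we have $c_1(N^\pm)=k^\pm F$ for integers $k^\pm$.
Classes $B^\pm$ in $N^\pm$ with $B^+\cdot F=B^-\cdot F\neq0$ glue to a class in the symplectic sum $X$. On this class $c_1(X)$ takes the value $(k^++k^--2)\,B^+\cdot F$.
Thus $k^++k^-=2$, and we may assume $k^+\ge1$.
By the first fact, $N^+$ is $\mathbb{P}^2\#9\overline{\mathbb{P}}{}^2$, and by the second, $k^+=1$.
So $k^-=1$, and the same holds for $N^-$.

We work on one side and omit the sign. Write
\[
H_2(N,\Z)=\langle E,F\rangle\oplus E_8(-1),\qquad E^2=-1,\quad E\cdot F=1,
\]
and put $|y|^2=-y\cdot y$ on $E_8(-1)\otimes\R$. Then $[\omega]=mE+sF+x$ with $s\in\R$ and $x\in E_8(-1)\otimes\R$.
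A class orthogonal to $F$ is represented by a cycle disjoint from $F$. This is a cycle in $X$, so it has integral area.
As $E_8$ is unimodular, $x\in E_8(-1)$.

For $y\in E_8(-1)$, the class $E_y=E+y+\frac12|y|^2F$ satisfies $E_y^2=-1$ and $E_y\cdot F=1$. So it has positive area.
A direct computation gives
\[
[\omega]^2=2m\,[\omega]\cdot E_y+\delta,\qquad\delta=m^2-|x-my|^2 .
\]
The covering radius of $E_8$ is $1$ \cite[Chapter 4, \S8]{CS}, so we can choose $y$ with $\delta\ge0$.
If $m=1$, we choose $y=x$, so that $\delta=1$.

Represent the two chosen classes $E_y^\pm$ by surfaces meeting $F$ transversally at a single, common point.
Their preimages in $M^\pm$ are bounded by the same circle with opposite orientations, so they form a cycle in $X$.
The sum $e$ of their areas is therefore a positive integer, and
\[
\ell^2=2me+\delta^++\delta^- .
\]
If $m\ge2$, the first term is at least $4$. If $m=1$, the sum is at least $2+1+1$.
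\end{proof}

\section{Proof of Theorem \ref{thm:main} and Corollary \ref{cor:main}}

\subsection{Proof of Theorem \ref{thm:main}}
The necessity of the conditions in $(ii)$ and $(iii)$ follows from Lemma \ref{lem:irr} and Proposition \ref{prop:obstruction}.
Their sufficiency and the last assertion follow from Proposition \ref{prop:exist}, which also proves $(i)$ when $\rho(X)\le19$.
If $\rho(X)=20$, then $X$ is projective and has an elliptic fibration $\pi$ \cite[Chapter 11, Proposition 1.3]{H}.
For a coordinate $s$ centered at a regular value, $\log|s\circ\pi|$ defines a band over a small annulus. \qed

\subsection{Proof of Corollary \ref{cor:main}}
Take a band $\varphi\colon V\to I$ whose levels satisfy $(*)$. The universal covering of a leaf gives $(i)$.
For $(ii)$, consider the forms $\psi(\varphi)\,d\varphi\wedge d^c\varphi$, where $\psi\ge0$ is smooth with compact support in $I$ and integral $1$.
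They are closed and semipositive, and their squares vanish.
Each is cohomologous to the current of the invariant measure $|d^c\varphi|$ on a level.
This class is not proportional to a rational one, by Lemma \ref{lem:irr}. \qed

\section{Persistence without small divisors}\label{sec:persist}

In this section we prove Theorem \ref{thm:persist}.
We use the fact that a real $2$-plane in a complex surface is a complex line exactly when a non-zero $(2,0)$-form vanishes on it.
We write $\F_\nu$, $Z_\nu$ and $S_\nu$ for the objects attached to the frame $(\theta_\nu,\zeta_\nu)$.

\subsection{The equation}
Choose a vector field $\xi$ on $M$ with $\theta_0(\xi)=1$. Let $J$ be the complex structure of $X_0$.
Since $T\F_0$ is the complex tangent bundle of $M$, the field $J\xi$ is transverse to $M$.
For a small disc $D\subset\C$, define $E\colon M\times D\to X_0$ by
\[
E(x,u)=\exp_x(\re u\cdot\xi+\im u\cdot J\xi),
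\]
using any Riemannian metric. Note that
\begin{equation}\label{eq:normal}
\sigma_0(\re u\cdot\xi+\im u\cdot J\xi,\,Y)=u\,\zeta_0(Y)\qquad(Y\in T\F_0).
\end{equation}

By $(a)$ and Hodge theory, $\sigma_\nu|_M=\theta_\nu\wedge\zeta_\nu+d\beta_\nu$ with $\beta_\nu\to\beta_0=0$ in $C^\infty$.
Let $\mathcal K$ be the homotopy operator of the radial contraction of $M\times D$ onto $M$.
Put $\lambda_\nu=\beta_\nu+\mathcal K(E^*\sigma_\nu)$, pulling forms on $M$ back to $M\times D$. Then
\[
E^*\sigma_\nu=\theta_\nu\wedge\zeta_\nu+d\lambda_\nu,\qquad\lambda_\nu\to\lambda_0\ \text{ in $C^\infty_{\rm loc}$}.
\]
By \eqref{eq:normal}, $\lambda_0(Y)=u\zeta_0(Y)+O(|u|^2)$ for $Y\in T\F_0$. On vectors tangent to $D$, the form $\lambda_0$ is $O(|u|)$.

For a function $u\colon M\to D$ with graph map $\Gamma_u(x)=(x,u(x))$, put
\begin{gather*}
\mathfrak a_\nu(u)=(\Gamma_u^*\lambda_\nu)(Z_\nu),\qquad
\mathfrak b_\nu(u)=(\Gamma_u^*\lambda_\nu)(\bar Z_\nu),\\
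\mathfrak c_\nu(u)=(\Gamma_u^*E^*\sigma_\nu)(Z_\nu,\bar Z_\nu).
\end{gather*}
We wish to solve $\mathfrak c_\nu(u)=0$. Since $[Z_\nu,\bar Z_\nu]=0$,
\begin{equation}\label{eq:div}
\mathfrak c_\nu(u)=Z_\nu\mathfrak b_\nu(u)-\bar Z_\nu\mathfrak a_\nu(u).
\end{equation}
Each of the three expressions is a smooth function of $x\in M$ and of the triple $(u,Z_\nu u,\bar Z_\nu u)\in D\times\C^2$. No derivative transverse to $\F_\nu$ occurs.
These functions converge in $C^\infty_{\rm loc}$ to the ones with index $0$.
By the expansion of $\lambda_0$ and \eqref{eq:div},
\begin{equation}\label{eq:quad}
\mathfrak a_0(u)-u,\qquad\mathfrak b_0(u),\qquad\mathfrak c_0(u)+\bar Z_0u
\end{equation}
vanish to second order where the triple is zero.

\subsection{Solution of the equation}
Let $\mathcal B_\nu$ be the Banach space of all $u\in\Sob$ with $\bar Z_\nu u\in\Sob$, with norm $\|u\|_\nu=\|u\|+\|\bar Z_\nu u\|$.
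By tameness, $Z_\nu u=S_\nu\bar Z_\nu u\in\Sob$ and $\|Z_\nu u\|\le K\|u\|_\nu$.
Hence $\mathfrak a_\nu,\mathfrak b_\nu,\mathfrak c_\nu$ are smooth maps to $\Sob$ from a ball in $\mathcal B_\nu$ whose radius is independent of $\nu$. Define
\[
\mathcal N_\nu(u)=\mathfrak a_\nu(u)-S_\nu\mathfrak b_\nu(u).
\]
By \eqref{eq:div} and tameness,
\begin{equation}\label{eq:key}
\bar Z_\nu\mathcal N_\nu(u)=-\mathfrak c_\nu(u).
\end{equation}
So $\mathcal N_\nu$ is a smooth map into $\mathcal B_\nu$, and
\begin{align*}
\mathcal N_\nu(u)-u&=(\mathfrak a_\nu(u)-u)-S_\nu\mathfrak b_\nu(u),\\
\bar Z_\nu(\mathcal N_\nu(u)-u)&=-(\mathfrak c_\nu(u)+\bar Z_\nu u).
\end{align*}
From \eqref{eq:quad} and the usual composition estimates in $\Sob$, we obtain a constant $C$ and numbers $\varepsilon_\nu\to0$ such that
\[
\|\mathcal N_\nu(0)\|_\nu\le\varepsilon_\nu,\qquad\|D\mathcal N_\nu(u)-\mathrm{id}\|\le C\|u\|_\nu+\varepsilon_\nu .
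\]

For large $\nu$, the contraction principle and the inverse function theorem now give a smooth curve $s\mapsto u^s_\nu\in\mathcal B_\nu$, defined for real $s$ near $0$, with
\[
\mathcal N_\nu(u_\nu^s)=is .
\]
As $\nu\to\infty$, both $u^0_\nu$ and $\partial_su_\nu^s|_{s=0}-i$ tend to $0$ in $\Sob$.
Fix a large $\nu$, and put $\Phi(x,s)=E(x,u^s_\nu(x))$.
Then $\Phi(\cdot,0)$ is $C^1$-close to the inclusion of $M$, and $\partial_s\Phi(\cdot,0)$ is close to $J\xi$.
So $\Phi$ is a $C^3$ embedding of $M\times I$ for a small interval $I$, and each $\Phi(M\times\{s\})$ is isotopic to $M$.

By \eqref{eq:key}, $\mathfrak c_\nu(u^s_\nu)=0$.
Thus $\Phi(\cdot,s)$ maps each leaf of $\F_\nu$ onto a complex curve in $X_\nu$.
This map is quasiconformal because $M$ is compact.
By $(b)$, the image curves are therefore biholomorphic to $\C$ or $\C^*$, and are dense in $\Phi(M\times\{s\})$.

\subsection{The pluriharmonic function}
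Identify $M\times I$ with its image, and use foliated coordinates in which $\theta_\nu=dt$.
Let $\eta_1$ and $\eta_2$ be the restrictions to the leaves of $\iota_{\partial_t}\sigma_\nu$ and $\iota_{\partial_s}\sigma_\nu$. They do not depend on the coordinates.
They are of type $(1,0)$. They are closed along the leaves by Cartan's formula, since $\sigma_\nu$ is closed and vanishes on all leaves. So they are holomorphic.

The vectors $\partial_t,\partial_s$ form a real basis of the normal bundle of a leaf.
Hence $\kappa=\eta_2/\eta_1$ is a leafwise holomorphic function with values in $\C\setminus\R$.
It is bounded on each $M\times\{s\}$, so it is constant on each leaf by Liouville's theorem.
By density of the leaves, $\kappa$ depends only on $s$.

Consider the closed form $\eta=\theta_\nu+\kappa(s)\,ds$.
For every tangent vector $Y$, the restriction of $\iota_Y\sigma_\nu$ to the leaf is $\eta(Y)\eta_1$.
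So $\eta$ is of type $(1,0)$, and hence holomorphic.
The function $\varphi=\int\im\kappa(s)\,ds$ satisfies $d\varphi=\im\eta\ne0$, so it is a pluriharmonic submersion.
Its fibers are the hypersurfaces $M\times\{s\}$. This proves Theorem \ref{thm:persist}. \qed

\end{document}
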